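\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Dd}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Flux}{Flux}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Non-uniqueness of Weak Wave Maps for All Finite Energy Data}
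\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every energy-supercritical dimension $d\geq 3$ the Cauchy problem for wave maps $\R^{1+d}\to\Sp^2$ has a continuum of global weak solutions for \emph{every} choice of finite energy data, smooth and constant data included. These solutions attain their data strongly, and their energy exceeds the initial one by an arbitrarily small amount. They are obtained from a penalization which retains topological information, combined with a shooting argument along a family of pairs of dipoles.

As an application we find smooth data with a continuum of global weak solutions that all satisfy the local energy inequality on cones based at the initial time.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Wave maps from Minkowski space $\R^{1+d}$ to the unit sphere $\Sp^2\subset\R^3$ are the critical points of the action $\frac12\int|\nabla u|^2-|\partial_tu|^2\,dxdt$. They solve the Cauchy problem
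\begin{equation}\label{eq:CP}
 \partial_t^2u-\Delta u=\left(|\nabla u|^2-|\partial_tu|^2\right)u,\qquad u(0)=f,\quad\partial_tu(0)=g.
\end{equation}
Scaling leaves $\dot H^{d/2}\times\dot H^{d/2-1}$ invariant, so the energy space $\dot H^1\times L^2$ is supercritical when $d\geq3$. Global weak solutions in the energy space nevertheless exist for all data, by the penalization method of Shatah \cite{Sh}. This article is about their uniqueness.

The positive results need low dimension or extra information. For $d=1$ weak solutions are unique, by Zhou \cite{Zh}. Masmoudi and Planchon \cite{MP} proved unconditional uniqueness at the critical regularity for $d\geq4$. Struwe \cite{St} showed that a smooth solution, while it lasts, is the only weak solution whose energy stays below its initial value.

The first counterexamples came from self-similar solutions in equivariant geometries, see Shatah and Tahvildar-Zadeh \cite{STZ}, Cazenave, Shatah and Tahvildar-Zadeh \cite{CST} and Germain \cite{Ge}. For the target $\Sp^2$ and $d=3$, Widmayer \cite{Wi} found data with two local weak solutions, in analogy with the result of Coron \cite{Co} for the heat flow. His data are built from a singular harmonic map, and he tells the solutions apart by a local energy inequality. In all these works the branching takes place at a singularity of specially chosen data. For $d=2$ there are examples below the energy space by D'Ancona and Georgiev \cite{DG}, and Jendrej, Lawrie and Rodriguez \cite{JLR} constructed equivariant solutions in which a bubble emerges, with a jump of the energy, from particular regular data. For semilinear wave equations, Qu and Zhang \cite{QZ} recently obtained non-trivial singular weak solutions with zero data.

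Our construction draws on the theory of harmonic maps with prescribed singularities. Brezis, Coron and Lieb \cite{BCL} showed that a dipole, that is a pair of point singularities of opposite degrees, costs an energy proportional to its length, and that minimizing sequences concentrate on the segment between its ends. Dipoles underlie the singular harmonic maps of Hardt, Lin and Poon \cite{HLP} and Rivi\`ere \cite{Ri}. Closest to our work is the recent construction by Ziener \cite{Zi} of a non-constant weakly harmonic map with constant trace. He prescribes four singularities and minimizes in a symmetry class, in which concentration costs more than an explicit competitor. We also use two dipoles and a comparison of this kind, but neither symmetry nor minimization is available for \eqref{eq:CP} with general data.

\subsection{Plan of the Article}
Throughout, $d\geq3$. Our main results are Theorems \ref{thm:all} and \ref{thm:smooth}. The first says that \emph{there are no finite energy data for which the weak solution of \eqref{eq:CP} is unique}. For all data and all $\varepsilon>0$ there is a continuum of global solutions with $E(u;t)\leq E(u;0)+\varepsilon$, no two of which agree on any initial time interval. The second says that the local energy inequality of \cite{Wi} does not restore uniqueness, even for smooth data.

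Section \ref{sec:wwm} contains the definitions and a monotonicity formula for a scale invariant energy in a forward light cone. In section \ref{sec:family} we describe a path of maps along which two antiparallel dipoles first grow long and then grow thick. We show that any path with the same singularities and nearly the same energy must pass through a map that is far from all constants in $L^2$. In section \ref{sec:penal} we insert our path into the data at a tiny scale $h$. We evolve it by a penalized equation that drags the singularities apart and prevents others from forming. By monotonicity the evolved path has gained almost no scale invariant energy at a time $T$ independent of $h$, so one of its members is far from constant at scale $T$. This property survives the limit $h\to0$, while the forces we have added disappear from the equation. Theorem \ref{thm:all} follows.

In section \ref{sec:smooth} we pay for the excess $\varepsilon$ with the energy lost at a blow-up, and obtain Theorem \ref{thm:smooth}. Two computations are left to the appendices. The critical dimension $d=2$ is not covered by our method, see Remark \ref{rem:sharp}.

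\subsection{Notation}
We write $\nabla u$ for the spatial gradient and $Du=(\partial_tu,\nabla u)$. Roman indices are spatial, Greek ones include time, and repeated indices are summed. Balls $B_\rho$ are centered at the origin unless a center is given, and $\fint$ is the average. We fix a smooth non-increasing function $\vartheta:\R\to[0,1]$ with $\vartheta=1$ on $(-\infty,1]$ and $\vartheta=0$ on $[2,\infty)$. Unless we say otherwise, the positive constants $c,C$ depend only on $d$.

\section{Weak Wave Maps and Their Energy}\label{sec:wwm}
\begin{definition}
A pair $(f,g)$ of maps $\R^d\to\R^3$ is called \emph{finite energy data} if $\nabla f,g\in L^2$, $|f|=1$ and $f\cdot g=0$. A \emph{global weak solution} of \eqref{eq:CP} is a map $u\in C([0,\infty);L^2_{loc})$ with $|u|=1$ a.e., such that $t\mapsto Du(t)$ is weakly continuous in $L^2(\R^d)$, $(u,\partial_tu)(0)=(f,g)$, and the equation holds in the sense of distributions.
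\end{definition}

\begin{remark}\label{rem:def}
Testing with $u\times\psi$ shows that for such maps the equation is equivalent to
\begin{equation}\label{eq:cons}
 \partial_t(u\times\partial_tu)-\partial_i(u\times\partial_iu)=0,
\end{equation}
see \cite{Sh}. At every time $(u,\partial_tu)$ is again finite energy data. By \eqref{eq:cons} and weak continuity we may stop $u$ there and continue with any weak solution for these data. In the same way all our solutions extend to negative times.
\end{remark}

\subsection{The Local Energy Inequality}
The energy is $E(u;t):=\frac12\int|Du(t)|^2dx$. We localize it with weights rather than with sharp cones.

\begin{definition}
A \emph{cone weight} is a function $\phi(t,x)=\phi_0(t+|x-x_*|)$, where $x_*\in\R^d$ and $\phi_0:\R\to[0,1]$ is smooth, non-increasing and zero near $+\infty$. With $n=(x-x_*)/|x-x_*|$ we put
\[
 E_\phi(u;t):=\frac12\int\phi\,|Du(t)|^2dx,\qquad
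 \Flux_\phi(u;t):=\frac12\int_0^t\!\!\int|\partial_t\phi|\,|\nabla u-n\,\partial_tu|^2 .
\]
We say that $u$ satisfies the \emph{local energy inequality} if for all $t\geq0$ and all cone weights
\begin{equation}\label{eq:LEI}
 E_\phi(u;t)+\Flux_\phi(u;t)\leq E_\phi(u;0).
\end{equation}
\end{definition}

Letting $\phi_0$ tend to a step function gives the inequality of \cite{Wi}, flux included, on almost every backward cone based at $t=0$. Letting $\phi_0\uparrow1$ gives $E(u;t)\leq E(u;0)$.

\subsection{The Stress-Energy Tensor}
Let $F(u):=(|u|^2-1)^2/(1+|u|^2)$ for $u\in\R^3$. This function is radial, has bounded Hessian, and $F(u)\geq(|u|-1)^2$. Our approximate solutions will be $\R^3$-valued and solve
\begin{equation}\label{eq:pen}
 \partial_t^2u-\Delta u+Kt^{-2}(\nabla F)(u)=\cF,\qquad t\geq h,
\end{equation}
with constants $h,K>0$ and a force $\cF\in L^1_tL^2_x$. Set $P:=Kt^{-2}F(u)$ and $\cL:=\frac12|\nabla u|^2-\frac12|\partial_tu|^2+P$. The symmetric stress-energy tensor $S$ has components
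\[
 S_{00}=e:=\tfrac12|Du|^2+P,\qquad S_{0j}=\partial_tu\cdot\partial_ju,\qquad S_{ij}=\partial_iu\cdot\partial_ju-\delta_{ij}\cL .
\]
Since $P\geq0$, we have $S(Y,Y')\geq0$ for future directed causal vectors $Y,Y'$. Moreover\footnote{Our solutions lie in $C_tH^1_{loc}\cap C^1_tL^2_{loc}$. Mollifying them in $x$ changes $\cF$ by a term that tends to zero in $L^1_tL^2_x$ on compact sets. This justifies the integrated inequalities that we derive by multiplying the equation.}
\begin{equation}\label{eq:divS}
 \partial_tS_{0\beta}-\partial_iS_{i\beta}=\cF\cdot\partial_\beta u-\tfrac2tP\,\delta_{0\beta}.
\end{equation}

Put $\gamma:=2/(d-1)$ and $R(t):=t+t^{1+\gamma}$, and for $|x|\leq t$ define
\[
 X:=X^0\left(\partial_t+\frac xR\cdot\nabla\right),\qquad X^0:=\frac{R}{(R^2-|x|^2)^{(d-1)/2}} .
\]
With $R=t$ this would be the classical multiplier which gives the energy on hyperbolic space in self-similar variables. Shifting the vertex removes its singularity on the light cone, as in Sterbenz and Tataru \cite{ST}. We let the shift grow with time. Note that
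\begin{equation}\label{eq:Xe}
 X^0\geq R^{2-d},\qquad |S(\partial_t,X)-X^0e|\leq\frac{|x|}{R}X^0e .
\end{equation}
The following lemma is proved in appendix \ref{app:mono}.

\begin{lemma}[Monotonicity]\label{lem:mono}
Let $u$ solve \eqref{eq:pen} with $\cF$ supported in $\{|x|\leq t/4\}$, and suppose that $\int_{h<|x|<\rho}e(h)\,dx\leq M\rho^d$ for all $\rho>h$. Then for $h\leq\tau\leq1$
\[
 \left[\int_{|x|<t}S(\partial_t,X)\,dx\right]_{t=h}^{t=\tau}\leq\int_h^\tau\!\!\int\cF\cdot Xu\,dxdt+CM\tau .
\]
\end{lemma}

\section{A Special Family of Maps}\label{sec:family}
Time plays no role in this section. Let $k:=d-2$ and write points of $\R^d$ as $y=(\zeta,z)\in\C\times\R^k$. Balls in $\R^k$ are denoted by $B^k_r$, and
\[
 \mu_r:=8\pi|B_r^k|,\qquad\Sigma_r:=\{1,-1\}\times\partial B^k_r .
\]
The set $\Sigma_r$ has codimension three. For $d=3$ it consists of four points. For a map $U$ into $\Sp^2$ we write $J_{ij}=U\cdot(\partial_iU\times\partial_jU)$, so that $|J_{12}|\leq\frac12|\nabla_\zeta U|^2$. We use a large parameter $L$, together with
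\[
 \beta:=L^{-5k},\qquad\eta:=L^{-3}\beta .
\]
The constants $c,C$ in this section do not depend on $L$.

\subsection{Two Antiparallel Dipoles}
Let $p\in\Sp^2$, and let $\Pi:\C\cup\{\infty\}\to\Sp^2$ be an inverse stereographic projection with $\Pi(0)=p$ and $J_{12}>0$. Different choices differ by a rotation, which affects none of the constants below. For $b\geq4$ define
\[
 \Phi(\zeta):=\frac{\vartheta(|\zeta|/b)}{\zeta-1}\quad\text{if }\operatorname{Re}\zeta\geq0,\qquad\Phi(\zeta):=\Phi(-\bar\zeta)\quad\text{if }\operatorname{Re}\zeta<0,
\]
and $w_\lambda:=\Pi(\lambda\Phi)$ for $0<\lambda\leq1$.

On the half disk $\{\operatorname{Re}\zeta>0,\,|\zeta|<b\}$ both $\frac12|\nabla w_\lambda|^2$ and $J_{12}$ equal $4\lambda^2/(\lambda^2+|\zeta-1|^2)^2$. This function has integral $4\pi$ over $\C$, of which at least $c\lambda^2$ comes from the left half plane. The region $|\zeta|\geq b$ contributes at most $C\lambda^2b^{-2}$ to the energy of $w_\lambda$. We can therefore fix $b$ so large that the first of the inequalities
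\begin{equation}\label{eq:w}
 \frac12\int_\C|\nabla w_\lambda|^2\leq8\pi-c\lambda^2,\qquad\int_\C|\partial_\lambda w_\lambda|^2\leq C\log\frac2\lambda
\end{equation}
holds. The second follows from $|\partial_\lambda w_\lambda|^2\leq4/(\lambda^2+|\zeta-1|^2)$ for $\operatorname{Re}\zeta\geq0$. Also, the Jacobian $J_{12}$ of $w_\lambda$ converges as a measure to $4\pi(\delta_1-\delta_{-1})$ when $\lambda\to0$.

Let $\Dd:=\{|\zeta|<3b\}$ and $Q:=\Dd\times B^k_{2L}$. For maps on $Q$ put
\[
 \cD(U):=\frac12\int_Q|\nabla U|^2dy,\qquad\osc U:=\min_{\xi\in\R^3}\|U-\xi\|_{L^2(Q)} .
\]
For $0<a\leq1$ and $0<r\leq L$ define
\[
 W_{a,r}(\zeta,z):=w_{a(1-|z|/r)}(\zeta)\quad\text{if }|z|<r,\qquad W_{a,r}(\zeta,z):=p\quad\text{otherwise}.
\]
This map equals $p$ outside a compact subset of $Q$ and is locally Lipschitz off $\Sigma_r$. Near $\zeta=1$, with $\lambda=a(1-|z|/r)>0$, its gradient is at most $C(1+a/r)/(\lambda+|\zeta-1|)$. Hence
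\begin{equation}\label{eq:Wgrad}
 |\nabla W_{a,r}|\leq C_{a,r}/\dist(\cdot,\Sigma_r),
\end{equation}
with $C_{a,r}$ locally bounded in $(a,r)$, and $W_{a,r}\in H^1(Q)$. Changing $a$ composes $W_{a,r}$ with a M\"obius map and changing $r$ dilates $z$, so the dependence on $(a,r)$ is continuous in $H^1(Q)$. By \eqref{eq:w},
\[
 \cD(W_{a,r})\leq\mu_r+a^2r^{k-2}\left(C\log\tfrac2a-cr^2\right).
\]

Take $r=L$ with $L$ large. The last term is then below $-1$ for $a=1$. It is below $\eta$ for all $a$, because it is positive only if $a\leq2e^{-cL^2/C}$. Next choose $r_0\in(0,1)$ with $\mu_{r_0}\leq\eta$, and then $a_0$ so small that the last term is below $\eta$ for $a=a_0$ and all $r\in[r_0,L]$. Let $(a_\theta,r_\theta)$, $0\leq\theta\leq1$, run along the polygon from $(a_0,r_0)$ through $(a_0,L)$ to $(1,L)$, and write $W_\theta:=W_{a_\theta,r_\theta}$. Then
\begin{equation}\label{eq:path}
 \cD(W_\theta)\leq\mu_{r_\theta}+\eta,\qquad\cD(W_0)\leq2\eta,\qquad\cD(W_1)\leq\mu_L-1 .
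\end{equation}

\subsection{The Excess}
Let $\cA_r$ be the set of maps in $H^1(Q;\Sp^2)$ that are locally Lipschitz off $\Sigma_r$ and agree with some $W_{a,r}$ near $\Sigma_r$. No condition is imposed on $\partial Q$.

Fix $\chi\in C_c^\infty(\Dd;[-1,1])$ with $\chi(\pm1)=\pm1$. Since $1\pm\chi$ are non-negative with bounded Hessian, $|\nabla\chi|^2\leq C(1-|\chi|)$. For $U\in H^1(Q;\Sp^2)$ set
\[
 I(z):=\frac12\int_\Dd|\nabla_\zeta U|^2d\zeta,\qquad q(z):=\int_\Dd\chi J_{12}\,d\zeta,\qquad Z:=\frac12\int_Q|\nabla_zU|^2dy ,
\]
so that $|q|\leq I$. The \emph{excess} $\cX(U):=\cD(U)-\int q\,dz$ is continuous on $H^1(Q;\Sp^2)$, and
\begin{equation}\label{eq:exc}
 Z+\frac12\int_Q(1-|\chi|)|\nabla_\zeta U|^2\leq Z+\int(I-q)\,dz=\cX(U)\leq2\cD(U).
\end{equation}

\begin{lemma}\label{lem:q}
If $U\in\cA_r$, then $q-8\pi\mathbf 1_{B^k_r}$ belongs to $W^{1,1}(B^k_{2L})$, and its gradient has $L^1$ norm at most $C\sqrt{Z\cX(U)}$.
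\end{lemma}
\begin{proof}
Let $3\leq j\leq d$. The area form of $\Sp^2$ is closed, so the distribution $\partial_jJ_{12}+\partial_1J_{2j}+\partial_2J_{j1}$ vanishes wherever the map is locally Lipschitz. It is thus supported in $\Sigma_r$, and it is the same for $U$ and $W_{a,r}$. Integrating it against $\chi(\zeta)$, we see that
\[
 \partial_jq-\int_\Dd(J_{2j}\partial_1\chi+J_{j1}\partial_2\chi)\,d\zeta
\]
is supported in $\{|z|=r\}$ and is the same for both maps. For $W_{a,r}$ the function $q$ vanishes outside $B^k_r$ and tends to $8\pi$ as $|z|\uparrow r$. So the displayed distribution is $8\pi\partial_j\mathbf 1_{B^k_r}$. Finally, $\int|\nabla\chi||\nabla_\zeta U||\nabla_zU|\leq C\sqrt{Z\cX(U)}$ by \eqref{eq:exc}.
\end{proof}

The next lemma is a form of the familiar quantization of concentrating Jacobians (compare \cite{BCL}).

\begin{lemma}\label{lem:quant}
For every $\sigma>0$ there is $\nu_1>0$ with the following property. If $w\in H^1(\Dd;\Sp^2)$ satisfies $\int\chi J_{12}\geq5\pi$ and $\|w-\xi\|_{L^2(\Dd)}\leq\nu_1$ for some $\xi\in\R^3$, then $\frac12\int|\nabla w|^2\geq8\pi-\sigma$.
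\end{lemma}
\begin{proof}
Otherwise there are maps $w_n$ with energy below $8\pi-\sigma$ and $\int\chi J_{12}\geq5\pi-o(1)$, which converge in $L^2$ to a constant $\xi\in\Sp^2$. Smooth maps are dense in $H^1(\Dd;\Sp^2)$ by \cite{SU}, so we may take them smooth.

Fix a small $\epsilon>0$. By Fubini's theorem we can cover the support of $\chi$ with the squares $O\subset\Dd$ of a grid of mesh $\epsilon$, translated depending on $n$, on whose edges $w_n-\xi$ is bounded in $H^1$ and tends to zero in $L^2$. It then tends to zero uniformly there. The loops $w_n|_{\partial O}$ have bounded length and shrink to a point, so $\int_OJ_{12}=4\pi d_O+o(1)$ with integers $d_O$. Freezing $\chi$ on each square gives $5\pi\leq4\pi\sum|d_O|+C\epsilon+o(1)$. Hence $\sum|d_O|\geq2$, and the energy is at least $\sum|\int_OJ_{12}|\geq8\pi-o(1)$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:gap}
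If $L$ is large, there is $\nu>0$ such that the following holds for $0<r\leq L$. If $U\in\cA_r$ satisfies
\[
 \osc U\leq\nu,\qquad\cD(U)\leq\mu_r+3\eta,\qquad\cX(U)\leq\beta,
\]
then $\cX(U)\leq\beta/2$ and $\cD(U)\geq\mu_r-\frac12$.
\end{lemma}
\begin{proof}
Let $\varphi:=(8\pi\mathbf 1_{B_r^k}-q)_+$ and $s:=1+1/k$. On $\mathbb A:=B^k_{2L}\setminus B^k_L$ we have $\varphi\leq\min(I,I-q)$. Lemma \ref{lem:q} and the Sobolev--Poincar\'e inequality, rescaled from $B_2^k$, give
\begin{equation}\label{eq:SP}
 \|\varphi\|_{L^1}+\|\varphi\|_{L^s}\leq CL\left(\sqrt{Z\beta}+\int_{\mathbb A}\min(I,I-q)\,dz\right).
\end{equation}
By \eqref{eq:exc} the right side is at most $CL\beta$. So the set of $z\in B_r^k$ with $q(z)<5\pi$ has measure at most $C(L\beta)^s\leq CL^2\beta L^{-5}=C\eta$.

Take $\nu_1$ from Lemma \ref{lem:quant} with $\sigma=\eta/|B^k_L|$, and put $\nu:=\nu_1\sqrt\eta$. If $\xi$ realizes $\osc U$, then $\|U(\cdot,z)-\xi\|_{L^2(\Dd)}\leq\nu_1$ outside a set of $z$ of measure at most $\eta$. Hence $I\geq8\pi-\sigma$ on $B_r^k$ outside a set of measure $C\eta$, and
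\[
 \cD(U)\geq\int_{B^k_r}I\,dz\geq\mu_r-C\eta .
\]
This gives the second claim. With the upper bound on $\cD(U)$ it also gives $Z+\int_{\mathbb A}I\leq C\eta$. We insert this into \eqref{eq:SP} and find
\[
 \cX(U)\leq\cD(U)-\mu_r+\|\varphi\|_{L^1}\leq3\eta+CL\left(\sqrt{\eta\beta}+\eta\right)\leq CL^{-1/2}\beta\leq\beta/2 .\qedhere
\]
\end{proof}

We now fix $L\geq3$ so large that \eqref{eq:path} and Lemma \ref{lem:gap} hold. From here on $Q$, $\eta$, $\nu$ and the path $(a_\theta,r_\theta)$ depend only on $d$.

\begin{proposition}\label{prop:path}
Let $\theta\mapsto U_\theta\in\cA_{r_\theta}$ be continuous from $[0,1]$ to $H^1(Q)$, with $\cD(U_\theta)\leq\cD(W_\theta)+2\eta$ for all $\theta$. Then $\osc U_\theta>\nu$ for some $\theta$.
\end{proposition}
\begin{proof}
Suppose not. By \eqref{eq:path} and Lemma \ref{lem:gap}, the continuous function $\cX(U_\theta)$ avoids the interval $(\beta/2,\beta]$. It starts below this interval, since $\cX(U_0)\leq2\cD(U_0)\leq8\eta$. So $\cX(U_1)\leq\beta/2$, and Lemma \ref{lem:gap} gives $\cD(U_1)\geq\mu_L-\frac12$. But $\cD(U_1)\leq\mu_L-1+2\eta$ by \eqref{eq:path}.
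\end{proof}

\section{Weak Solutions by Topological Penalization}\label{sec:penal}
Let $(f,g)$ be finite energy data. We call $x_0\in\R^d$ \emph{good}, with constant $M$, if
\[
 \int_{B_\rho(x_0)}|\nabla f|^2+|g|^2\,dx\leq M\rho^d\qquad\text{for all }\rho>0 .
\]
By the Hardy--Littlewood maximal theorem almost every point is good with some $M$. In sections \ref{ssec:problem} and \ref{ssec:shoot} we work at one good point, which we move to the origin.

\subsection{The Penalized Problem}\label{ssec:problem}
Fix $\Lambda$ with $Q\subset B_{\Lambda-2}$. For a number $0<\delta\leq1/(4\Lambda)$ to be chosen, let
\[
 \ell(t):=\delta t(1+t^\gamma)^{-1/\gamma},\qquad U(t,y):=u(t,\ell(t)y)\quad\text{for }y\in B_\Lambda .
\]
Then $\Lambda\ell\leq t/4$. Since $\ell'/\ell=1/R$, we have $Xu=X^0\,\partial_tU$. Let $0<h<T$ be small, let $\theta\in[0,1]$, and put
\[
 K:=h^{-d-1},\qquad\kappa:=h^{1/4},\qquad N_\rho:=\{y:\dist(y,\Sigma_{r_\theta})<\rho\},\qquad\Omega:=B_{\Lambda-1}\setminus N_\kappa .
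\]

\subsubsection{The Data}
Poincar\'e's inequality on dyadic balls gives $p\in\Sp^2$ with $\int_{B_\rho}|f-p|^2\leq CM\rho^{d+2}$ for all $\rho$. We use this $p$ in the definition of $W_\theta$. The map $\tilde f:=f+\vartheta(|x|/h)(p-f)$ satisfies $\int_{B_{2h}}|\nabla\tilde f|^2\leq CMh^d$.

We bring $\tilde f$ back to the sphere by the projection of Hardt, Kinderlehrer and Lin \cite{HKL}. As $|\xi|^{-2}$ is locally integrable in $\R^3$, Fubini's theorem gives $\xi\in\R^3$ with $|\xi|<1/2$, $\tilde f\neq\xi$ a.e., and $\int_{B_{2h}}|\nabla\tilde f|^2|\tilde f-\xi|^{-2}\leq CMh^d$. Let $f_h$ be the radial projection of $\tilde f$ from $\xi$ onto $\Sp^2$. Then $f_h=p$ on $B_h$, $f_h=f$ outside $B_{2h}$, and $\int_{B_{2h}}|\nabla f_h|^2\leq CMh^d$. We prescribe
\begin{equation}\label{eq:data}
 u(h,x)=\begin{cases}W_\theta(x/\ell(h)),&|x|\leq h,\\ f_h(x),&|x|>h,\end{cases}\qquad\partial_tu(h,x)=g(x)\mathbf 1_{|x|>2h}.
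\end{equation}

\subsubsection{The Force}
Let $G(s):=(s/(1+s))^d$ for $s\geq0$. Its first two derivatives are bounded, and
\begin{equation}\label{eq:G}
 0\leq sG'(s)\leq d\,G(s),\qquad G'(s)\leq d\,G(s)^{1-1/d}.
\end{equation}
For $U,\Psi,\Psi'\in L^2(B_\Lambda;\R^3)$ define
\begin{align*}
 \var U(y)&:=\fint_{B_{2h}(y)}\fint_{B_{2h}(y)}|U(y')-U(y'')|^2\,dy'dy'',\\
 V(U)&:=K\int_\Omega G(\var U)\,dy+K\int_{N_{4\kappa}}|U-W_\theta|^2dy,\\
 \cB_U(\Psi,\Psi')&:=Kh^{3/2}\int_\Omega G'(\var U(y))\left(\fint_{B_{2h}(y)}\Psi\cdot\Psi'\right)dy .
\end{align*}
The second term of $V$ holds the singularities in place, and the first prevents new ones. The form $\cB_U$ is a friction, needed only to control the flux in \eqref{eq:LEI}. For $h\leq t\leq T$ we let $\cF(t)$ be the $L^2$ function supported in $\{|x|\leq\Lambda\ell(t)\}$ for which
\begin{equation}\label{eq:force}
 \int\cF\cdot X^0\,\Psi(x/\ell)\,dx=-\delta^{d-2}\big(V'(U)\Psi+\cB_U(\partial_tU,\Psi)\big)\qquad\text{for all }\Psi .
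\end{equation}
For $t>T$ we set $\cF=0$.

For fixed $h$, the nonlinear terms of \eqref{eq:pen} map $(u-f,\partial_tu)\in H^1\times L^2$ to $L^2$. They are Lipschitz on bounded sets and grow at most linearly, uniformly in $t\geq h$ and $\theta$. For a fixed argument they are continuous in $\theta$, and in $t\neq T$. By Duhamel's formula and Gronwall's inequality, problem \eqref{eq:pen}, \eqref{eq:data}, \eqref{eq:force} has a unique global solution, and at each time it depends continuously on $\theta$ in $H^1\times L^2$.

\subsection{The Shooting Argument}\label{ssec:shoot}
\begin{proposition}\label{prop:shoot}
There are $\delta,c_0>0$, depending only on $d$, such that the following holds whenever $0<h<T\leq c_0$ and $MT\leq c_0$. For all $\theta$ and $h\leq t\leq T$,
\begin{equation}\label{eq:bounds}
 t^{2-d}\int_{|x|\leq t/2}e(t)\,dx+V(U(t))+\int_h^t\cB_U(\partial_tU,\partial_tU)\leq C .
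\end{equation}
Moreover, there is a $\theta$ for which $\osc U(T)\geq\nu/2$.
\end{proposition}

\begin{proof}
We write $o(1)$ for quantities that tend to zero with $h$, at a rate depending only on $d$. They are as small as we like once $c_0$ is small.

\textbf{Energy.} Let
\[
 \cH(t):=\delta^{2-d}\int_{|x|<t}S(\partial_t,X)\,dx+V(U(t)).
\]
Lemma \ref{lem:mono} and \eqref{eq:force} with $\Psi=\partial_tU$ give
\[
 \cH(t)+\int_h^t\cB_U(\partial_tU,\partial_tU)\leq\cH(h)+C\delta^{2-d}MT .
\]
By \eqref{eq:Xe} the integrand in $\cH$ is non-negative, and on $\{|x|\leq\Lambda\ell\}$
\[
 \delta^{2-d}S(\partial_t,X)=\big(1+O(\delta+T^\gamma)\big)\,\ell^{2-d}e .
\]
By \eqref{eq:Wgrad} we have $V(W_\theta)\leq CK(h/\kappa)^{2d}=Ch^{d/2-1}$. Hence $\cH(h)\leq\cD(W_\theta)+C(\delta+T^\gamma)+o(1)$. Choosing first $\delta$ and then $c_0$ small, we obtain \eqref{eq:bounds} and
\begin{equation}\label{eq:sharp}
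 \frac12\int_{B_\Lambda}|\nabla U(t)|^2dy\leq\cD(W_\theta)+\eta .
\end{equation}
The part $P$ of $e$ in \eqref{eq:bounds} gives $K\int_{B_\Lambda}F(U)\leq C$, and therefore
\begin{equation}\label{eq:mod}
 \fint_{B_{2h}(y)}(|U(t)|-1)^2\leq Ch\qquad\text{for all }y\in B_{\Lambda-1}.
\end{equation}

\textbf{Return to the sphere.} Write $U=U(T)$ and $\bar U(y):=\fint_{B_h(y)}U$. The map $\bar U$ is Lipschitz on $Q$, with
\[
 \|\nabla\bar U\|_{L^2(Q)}\leq\|\nabla U\|_{L^2(B_\Lambda)},\qquad\|\bar U-U\|_{L^2(Q)}\leq Ch .
\]
Let $y\in Q\setminus N_{2\kappa}$. Then $B_h(y)\subset\Omega$, so $V(U)\leq C$ gives $y'\in B_h(y)$ with $G(\var U(y'))\leq Ch$. As $B_h(y)\subset B_{2h}(y')$, we get $\fint_{B_h(y)}|U-\bar U(y)|^2=o(1)$. With \eqref{eq:mod} this shows that $|\bar U(y)|=1+o(1)$. If also $y\in N_{3\kappa}$, the second term of $V$ and \eqref{eq:Wgrad} give
\[
 |\bar U(y)-W_\theta(y)|\leq C(Kh^d)^{-1/2}+Ch/\kappa\leq Ch^{1/2}.
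\]

Put $\vartheta_\kappa:=\vartheta(\dist(\cdot,\Sigma_{r_\theta})/\kappa-1)$ and $\tilde U:=\vartheta_\kappa W_\theta+(1-\vartheta_\kappa)\bar U$. Then $|\tilde U|=1+o(1)$ uniformly on $Q$. So
\[
 U_\theta:=\tilde U/|\tilde U|
\]
belongs to $\cA_{r_\theta}$ and depends continuously on $\theta$ in $H^1(Q)$. We have $|\nabla\vartheta_\kappa||\bar U-W_\theta|\leq Ch^{1/4}$. Since $\Sigma_r$ has codimension three, \eqref{eq:Wgrad} gives $\int_{N_{3\kappa}}|\nabla W_\theta|^2\leq C\kappa$. Thus \eqref{eq:sharp} implies
\[
 \cD(U_\theta)\leq\cD(W_\theta)+\eta+o(1)\leq\cD(W_\theta)+2\eta .
\]
Proposition \ref{prop:path} gives $\theta$ with $\osc U_\theta>\nu$. It remains to note that
\[
 \|U_\theta-U\|_{L^2(Q)}\leq\|U_\theta-\tilde U\|_{L^2(Q)}+\|W_\theta-U\|_{L^2(N_{3\kappa})}+\|\bar U-U\|_{L^2(Q)}=o(1).\qedhere
\]
\end{proof}

\subsection{Passage to the Limit}
We now run the construction at many points at once. Let $(x_j)_{j\in\N}$ be a convergent sequence of good points, with constants $M_j$. Let $T_j>0$ satisfy
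\begin{equation}\label{eq:Tj}
 T_j\leq c_0,\qquad M_jT_j\leq c_0,\qquad\sum_jT_j^{d-2}<\infty,\qquad\text{the }B_{4T_j}(x_j)\text{ are disjoint}.
\end{equation}
Fix $A\subset\N$. For $h>0$ the set $A_h:=\{j\in A:T_j>2h\}$ is finite. For each $j\in A_h$ we modify the data near $x_j$ as in \eqref{eq:data} and add the force $\cF_j$ of \eqref{eq:force}, centered at $x_j$. Here we use $T=T_j$ and the parameter $\theta=\theta_{j,h}$ provided by Proposition \ref{prop:shoot}. Let $u_h$ be the resulting global solution of \eqref{eq:pen}.

The force $\cF_j$ is supported in
\[
 \mathcal C_j:=\{h\leq t\leq T_j,\ |x-x_j|\leq t/2\},
\]
and depends only on the values of $u_h$ there. The energy estimate for a difference of solutions on $\{h\leq t\leq T_j,\,|x-x_j|\leq2T_j-t\}$ shows that on $\mathcal C_j$ the map $u_h$ agrees with the solution built for the single point $x_j$. So the conclusions of Proposition \ref{prop:shoot}, and \eqref{eq:mod}, hold for $u_h$ at each $x_j$, $j\in A_h$.

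\begin{lemma}\label{lem:energy}
For every cone weight $\phi$ and $\tau\geq h$, with $\tau_j:=\min(\tau,T_j)$,
\begin{multline*}
 \int\phi\,e(\tau)\,dx+\frac12\int_h^\tau\!\!\int|\partial_t\phi||\nabla u_h-n\,\partial_tu_h|^2\\
 \leq\int\phi\,e(h)\,dx+C\sum_{j\in A_h}\left(\phi(0,x_j)+h^{1/4}\Lip\phi\right)\tau_j^{d-2},
\end{multline*}
where $\Lip\phi$ is the Lipschitz constant on $\{t\geq0\}$.
\end{lemma}
\begin{proof}
Let $Y:=\partial_t$ outside the sets $\mathcal C_j$. On $\mathcal C_j$, with $x_j$ moved to the origin, let
\[
 Y:=\partial_t+\vartheta(4|x|/t)\left(2^dt^{d-2}X-\partial_t\right).
\]
There $|Y|+t|DY|\leq C$, and $Y-\partial_t$ is future directed causal or zero, because $2^dt^{d-2}X^0\geq4$. Therefore
\[
 S(\partial_t,Y)\geq e,\qquad S(\partial_t-n\cdot\nabla,Y)\geq S(\partial_t-n\cdot\nabla,\partial_t)\geq\tfrac12|\nabla u_h-n\,\partial_tu_h|^2 .
\]
We contract \eqref{eq:divS} with $\phi Y$ and integrate over $h\leq t\leq\tau$. The jump of $Y$ at $t=T_j$ has the favorable sign. On $\mathcal C_j$ we have $\phi\leq\phi(0,x_j)$. So by \eqref{eq:bounds} the terms containing $DY$, and the difference $S(\partial_t,Y)-e$ at $t=h$, contribute at most
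\[
 C\phi(0,x_j)\left(\int_h^{\tau_j}t^{d-3}dt+h^{d-2}\right)\leq C\phi(0,x_j)\tau_j^{d-2}.
\]

It remains to bound the work of $\cF_j$. We regard $\phi$ as a function of $(t,y)$. It is non-increasing in $t$, since the curves $t\mapsto(t,\ell(t)y)$ are timelike. As $\cB_U(\partial_tU,\phi\,\partial_tU)\geq0$, \eqref{eq:force} gives
\[
 \int\phi\,\cF_j\cdot Yu_h\,dx\leq-2^d(\delta t)^{d-2}\,V'(U)(\phi\,\partial_tU).
\]
Write $V(U)=\int\mathsf v\,dy$, where $\mathsf v\geq0$ is the integrand in its definition. On $B_{2h}(y)$ the function $\phi$ differs from $\phi(t,y)$ by at most $2h\Lip\phi$. Hence, using \eqref{eq:G} and Cauchy--Schwarz,
\begin{align*}
 \left|V'(U)(\phi\,\partial_tU)-\int\phi\,\partial_t\mathsf v\,dy\right|
 &\leq CKh\Lip\phi\int_\Omega G'(\var U)\Big(\var U\fint_{B_{2h}(y)}|\partial_tU|^2\Big)^{\frac12}dy\\
 &\leq Ch^{1/4}\Lip\phi\;V(U)^{\frac12}\,\cB_U(\partial_tU,\partial_tU)^{\frac12}.
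\end{align*}
By \eqref{eq:bounds} this error contributes at most $Ch^{1/4}\tau_j^{d-2}\Lip\phi$. Finally, an integration by parts with $\partial_t\phi\leq0$ and $V(U)\leq C$ yields
\[
 -\int_h^{\tau_j}t^{d-2}\int\phi\,\partial_t\mathsf v\,dydt\leq C\phi(0,x_j)\tau_j^{d-2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:limit}
Along a sequence $h\to0$ the maps $u_h$ converge to a global weak solution $u^A$ of \eqref{eq:CP}. For all cone weights and $t\geq0$ it satisfies
\begin{equation}\label{eq:LEIA}
 E_\phi(u^A;t)+\Flux_\phi(u^A;t)\leq E_\phi(u^A;0)+C\sum_{j\in A}\phi(0,x_j)\min(t,T_j)^{d-2}.
\end{equation}
Moreover, the maps $U^A_j(y):=u^A(T_j,x_j+\ell(T_j)y)$ obey $\osc U_j^A\geq\nu/2$ for $j\in A$.
\end{proposition}

\begin{proof}
\textbf{Compactness.} Each modification of the data adds at most $Ch^{d-2}$ to the energy, and $\sum_{j\in A_h}h^{d-2}\leq\sum_j\min(h,T_j)^{d-2}\to0$. Likewise $u_h(h)-f\to0$ in $L^2$. Lemma \ref{lem:energy} with $\phi\uparrow1$ bounds $\int e(t)\,dx$ uniformly in $t$ and $h$. Extend $u_h$ to $[0,h]$ by $u_h(h)$. Along a subsequence, $u_h\to u$ in $C_{loc}([0,\infty);L^2_{loc})$, $Du_h\to Du$ weakly-$*$ in $L^\infty L^2$, and $\theta_{j,h}\to\theta_j$ for each $j\in A$. We have $u(0)=f$, and $|u|=1$ because $\int F(u_h)\leq Ct^2/K$. The lower bound for the oscillation passes to the limit.

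\textbf{The equation.} Since $F$ is radial,
\begin{equation}\label{eq:consh}
 \partial_t(u_h\times\partial_tu_h)-\partial_i(u_h\times\partial_iu_h)=\sum_{j\in A_h}u_h\times\cF_j .
\end{equation}
On $\{t>0\}$ the left side converges to that of \eqref{eq:cons}. Let
\[
 \Gamma:=\bigcup_{j\in A}\left\{(t,x_j+\ell(t)y):\ 0<t\leq T_j,\ y\in\Sigma_{r_{\theta_j}}\right\},
\]
and test \eqref{eq:consh} with $\psi\in C_c^\infty(\{t>0\}\setminus\Gamma;\R^3)$. In this step constants may depend on $\psi$. Only a fixed finite set of indices $j$ contributes. For each of them we use \eqref{eq:force} with $\Psi=\tilde\psi\times U$, where $\tilde\psi$ is $\psi/X^0$ written in the variable $y$. For small $h$ it vanishes on $N_{4\kappa}$. Moreover,
\[
 (U(y')-U(y''))\cdot(\Psi(y')-\Psi(y''))=(U(y')-U(y''))\cdot\big((\tilde\psi(y')-\tilde\psi(y''))\times U(y'')\big).
\]
By \eqref{eq:mod} we have $\fint_{B_{2h}(y)}|U|^2\leq C$. By \eqref{eq:G}, \eqref{eq:bounds} and H\"older's inequality, $K\int_\Omega G'(\var U)\leq CK^{1/d}\leq Ch^{-4/3}$. Hence
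\begin{align*}
 |V'(U)\Psi|&\leq CKh\int_\Omega G'(\var U)(\var U)^{1/2}\leq Ch\,V(U)^{1/2}h^{-2/3}\leq Ch^{1/3},\\
 \cB_U(\Psi,\Psi)&\leq Ch^{3/2}h^{-4/3}=Ch^{1/6}.
\end{align*}
With Cauchy--Schwarz for $\cB_U$ and \eqref{eq:bounds}, this shows that $\iint\psi\cdot(u_h\times\cF_j)\to0$. So \eqref{eq:cons} holds off $\Gamma$.

Locally in $\{t>0\}$, the set $\Gamma$ lies in finitely many submanifolds of codimension three. There are thus cut-offs that vanish near $\Gamma$ and tend to $1$ in $H^1_{loc}$. As $u\times Du\in L^2_{loc}$, equation \eqref{eq:cons} holds across $\Gamma$.

\textbf{The data.} By \eqref{eq:cons} and the energy bound, $u\times\partial_tu$ is weakly continuous in $L^2$ on $[0,\infty)$. The same is then true of $\partial_tu=(u\times\partial_tu)\times u$, and it is clear for $\nabla u$. Let $x$ lie outside the closure of $\{x_j\}$, a countable set. In a fixed neighborhood of $(0,x)$, for small $h$, the forces vanish and the data are unchanged. There \eqref{eq:consh} gives $(u\times\partial_tu)(0)=f\times g$. Hence $\partial_tu(0)=g$.

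\textbf{The energy.} Average Lemma \ref{lem:energy} over $\tau\in[t,t+\epsilon]$, $t>0$, and let $h\to0$ using weak lower semicontinuity. Then let $\epsilon\to0$ using the weak continuity of $Du$. This gives \eqref{eq:LEIA}.
\end{proof}

For $A=\emptyset$ there are no forces. The construction is then essentially that of \cite{Sh}, and $u^\emptyset$ satisfies \eqref{eq:LEI}, as in \cite{Wi}.

\subsection{Non-uniqueness for All Data}
\begin{theorem}\label{thm:all}
Let $d\geq3$, let $(f,g)$ be any finite energy data, let $\varepsilon>0$, and let $B\subset\R^d$ be any open ball. Then \eqref{eq:CP} has a continuum of global weak solutions with the following properties.
\begin{enumerate}
 \item No two of them agree on $[0,\tau]\times\R^d$ for any $\tau>0$.
 \item Each satisfies $E(u;t)\leq E(u;0)+\varepsilon$ for all $t\geq0$. More precisely, for all cone weights,
 \[
  E_\phi(u;t)+\Flux_\phi(u;t)\leq E_\phi(u;0)+\varepsilon\sup_B\phi(0,\cdot).
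 \]
 \item Each attains the data strongly: $Du(t)\to(g,\nabla f)$ in $L^2(\R^d)$ as $t\downarrow0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take disjoint open balls in $B$ that converge to a point, and a good point $x_j$ in each. Choose the $T_j$ so small that \eqref{eq:Tj} holds and $C\sum T_j^{d-2}\leq\varepsilon$, with $C$ from \eqref{eq:LEIA}. Then every $u^A$ satisfies (2). By \eqref{eq:LEIA} we also have $\limsup_{t\downarrow0}E(u^A;t)\leq E(u^A;0)$, which together with weak continuity gives (3).

Suppose that $j\notin A$. We use \eqref{eq:LEIA} with $\phi=\vartheta((t+|x-x_j|)/(2T_j))$, for which the sum vanishes. This gives $\int_{B_{T_j}(x_j)}|\nabla u^A(T_j)|^2\leq M_j(4T_j)^d$. By Poincar\'e's inequality,
\[
 (\osc U^A_j)^2\leq CM_jT_j^2\leq CT_j ,
\]
which is less than $\nu^2/4$ for large $j$. For $j\in A$, on the other hand, $\osc U_j^A\geq\nu/2$. So if $A$ and $A'$ have infinite symmetric difference, then $u^A(T_j)\neq u^{A'}(T_j)$ for infinitely many $j$, while $T_j\to0$. There is a continuum of subsets of $\N$ whose pairwise symmetric differences are infinite, and (1) follows.
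\end{proof}

\begin{remark}
Take constant data and let $A$ consist of one index. We obtain a non-constant weak wave map on $\R^{1+d}$ that is constant outside a forward light cone with vertex at $t=0$, and has energy at most $C\min(t,T)^{d-2}$ for $t>0$. Here $T>0$ is as small as we please.
\end{remark}

\begin{remark}\label{rem:sharp}
Constant data show that $\varepsilon=0$ is not allowed in Theorem \ref{thm:all}, and by \cite{Zh} the theorem is false for $d=1$. We do not know whether all data have several weak solutions when $d=2$. In that case there is no singular set of codimension three by which to hold the bubbles, and the integral $\int_0t^{d-3}dt$ in Lemma \ref{lem:energy} diverges.
\end{remark}

\section{Non-Uniqueness under the Energy Inequality}\label{sec:smooth}
By weak-strong uniqueness, solutions that satisfy \eqref{eq:LEI} and have smooth data cannot branch before the first singularity. We show that they can branch afterwards. We need the following variant of the results of Struwe \cite{St} and Widmayer \cite{Wi}. A proof for all $d$ is given in appendix \ref{app:ws}.

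\begin{lemma}\label{lem:ws}
Let $v$ be a smooth wave map on $[0,T_*)\times\R^d$ whose data agree with the finite energy data $(f,g)$ on $B_{4T_*+4}$. Then $u^\emptyset=v$ on $[0,T_*)\times B_2$.
\end{lemma}

\begin{theorem}\label{thm:smooth}
For every $d\geq3$ there are smooth data $(f,g)$, with $f$ constant and $g=0$ outside a compact set, for which \eqref{eq:CP} has a continuum of global weak solutions satisfying the local energy inequality \eqref{eq:LEI}. In particular they all satisfy $E(u;t)\leq E(u;0)$ for $t\geq0$.
\end{theorem}

\begin{proof}
Rodnianski and Sterbenz \cite{RS} constructed a smooth wave map $v:[0,T_*)\times\R^2\to\Sp^2$, with $T_*<\infty$, that concentrates a harmonic map at the origin. In particular, $\liminf_{t\uparrow T_*}\int_{|x|<\rho}|Dv(t)|^2$ has a positive lower bound independent of $\rho>0$. We regard $v$ as a wave map on $[0,T_*)\times\R^d$ that does not depend on $x^3,\dots,x^d$. With $O_\rho:=\{x\in B_2:|(x^1,x^2)|<\rho\}$, there is then $c_1>0$ such that
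\[
 \liminf_{t\uparrow T_*}\frac12\int_{O_\rho}|Dv(t)|^2dx\geq c_1\qquad\text{for all }\rho>0 .
\]
Let $\psi(x):=\vartheta(|x|/(4T_*+4))$, and define
\[
 f(x):=v(0,\psi(x)x),\qquad g(x):=\psi(x)\,\partial_tv(0,\psi(x)x).
\]

On $[0,T_*]$ we take $u=u^\emptyset$. By Lemma \ref{lem:ws} it equals $v$ on $[0,T_*)\times B_2$. In \eqref{eq:LEI} we split the energy into the parts inside and outside $O_\rho$. We let $t\uparrow T_*$, using lower semicontinuity outside $O_\rho$, and then $\rho\to0$. The result is
\begin{equation}\label{eq:loss}
 E_\phi(u;T_*)+\Flux_\phi(u;T_*)\leq E_\phi(u;0)-c_1\inf_{B_2}\phi(T_*,\cdot).
\end{equation}

At time $T_*$ we restart, as in Remark \ref{rem:def}, with a solution that satisfies the local energy inequality from that time. At time $T_*+3$ we restart again, with any of the solutions of Theorem \ref{thm:all} for $B=B_1$ and $\varepsilon=c_1$. Time translates of cone weights are cone weights, so the inequalities for the three stages can be added. The last stage gains at most $c_1\sup_{B_1}\phi(T_*+3,\cdot)$. Points of $B_1$ and $B_2$ are at distance less than $3$, so
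\[
 \sup_{B_1}\phi(T_*+3,\cdot)\leq\inf_{B_2}\phi(T_*,\cdot).
\]
The gain is thus covered by the loss in \eqref{eq:loss}, and \eqref{eq:LEI} holds for all $t\geq0$.
\end{proof}

\begin{remark}
As in \cite{St,Wi}, the inequality compares with the initial time. We do not claim that the energy is monotone between later times. Since $\Sp^2$ is totally geodesic in $\Sp^n$, Theorem \ref{thm:smooth} and the non-uniqueness for constant data hold for all targets $\Sp^n$, $n\geq2$.
\end{remark}

\appendix

\section{Proof of the Monotonicity Formula}\label{app:mono}
\begin{proof}[Proof of Lemma \ref{lem:mono}]
Write $\varrho:=R^2-|x|^2$, $\omega:=\varrho^{-(d-1)/2}$ and $m_j:=S_{0j}$, so that $|m|\leq e$. Put
\[
 H:=S(\partial_t,X)=\omega(Re+x\cdot m),\qquad H_i:=S(\partial_i,X)=\omega(Rm_i+S_{ij}x^j).
\]
From the definition of $S$,
\[
 e-S_{ii}=(d-1)\cL+2P,\qquad R^2e+2R\,x\cdot m+S_{ij}x^ix^j=|R\partial_tu+x\cdot\nabla u|^2+\varrho\cL .
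\]
When we differentiate and use \eqref{eq:divS}, the terms with $\cL$ cancel, and we are left with
\begin{align*}
 \partial_tH-\partial_iH_i={}&\cF\cdot Xu-\frac{(d-1)\omega}{\varrho}|R\partial_tu+x\cdot\nabla u|^2-2\omega\left(\frac Rt-1\right)P\\
 &-(R'-1)\,\omega\left(\frac{(d-1)R}{\varrho}(Re+x\cdot m)-e\right).
\end{align*}
Here $R\geq t$ and $R'\geq1$. The last bracket is non-negative, because $Re+x\cdot m\geq(R-|x|)e$ and $(d-1)R\geq R+|x|$. So $\partial_tH-\partial_iH_i\leq\cF\cdot Xu$ for $|x|\leq t$.

Now let $n=x/|x|$. On $\{|x|=t\}$ we have $\varrho\geq t^{2+\gamma}$, hence $\omega\leq t^{-d}$. Thus for $t\leq1$
\begin{align*}
 H+H_in^i&=\omega\left(\frac{R+t}2|\partial_tu+\partial_nu|^2+\frac{R-t}{2}\left(|\nabla u|^2-|\partial_nu|^2+2P\right)\right)\\
 &\leq4t^{1-d}(e+m\cdot n).
\end{align*}
Let $\Upsilon(\tau):=\int_h^\tau\int_{|x|=t}(e+m\cdot n)\,d\sigma dt$. The force vanishes on $\{h<t<\tau,\ t<|x|<2\tau-t\}$. Integrating the time component of \eqref{eq:divS} over this region gives $\Upsilon(\tau)\leq M(2\tau)^d$. The contribution of the mantle of the cone is therefore at most
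\[
 4\int_h^\tau t^{1-d}\,d\Upsilon(t)=4\tau^{1-d}\Upsilon(\tau)+4(d-1)\int_h^\tau t^{-d}\Upsilon(t)\,dt\leq CM\tau .\qedhere
\]
\end{proof}

\section{Proof of Lemma \ref{lem:ws}}\label{app:ws}
\begin{proof}
Let $u=u_h$ be the approximate solution for $A=\emptyset$, and replace $v$ by $v(t-h,x)$. Fix $T'<T_*$. We work for $h\leq t\leq T'$ on the support of
\[
 \psi(t,x):=\vartheta\big(|x|+4(t-h)-4T_*-2\big),
\]
and constants may depend on $v$ and $T'$. Put $w:=u-v$, $\Theta:=v\times\partial_tv$ and $\lambda:=|\nabla v|^2-|\partial_tv|^2$. As $\partial_tv=\Theta\times v$, we have
\[
 \Xi:=\partial_tw-\Theta\times w=\partial_tu-\Theta\times u .
\]
The equations for $u$ and $v$ give
\begin{align*}
 (\partial_t^2w-\Delta w)\cdot\Xi&=-Kt^{-2}\partial_tF(u)-\lambda\,\partial_t(u\cdot v)\\
 &\leq-\partial_tP+\lambda\,w\cdot\partial_tw-\tfrac\lambda2\partial_t(|u|^2-1).
\end{align*}
The left side equals
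\[
 \partial_t\left(\tfrac12|Dw|^2-\partial_tw\cdot(\Theta\times w)\right)-\partial_i(\partial_iw\cdot\Xi)+O(|w||Dw|).
\]
Let $\tilde e:=\frac12|Dw|^2-\partial_tw\cdot(\Theta\times w)+P+(1+2\sup|\Theta|^2)|w|^2$. Then $\tilde e\geq\frac14|Dw|^2+(1+|\Theta|^2)|w|^2$, the vector $(\partial_iw\cdot\Xi)_i$ has length at most $4\tilde e$, and
\[
 \partial_t\tilde e-\partial_i(\partial_iw\cdot\Xi)\leq C\tilde e-\tfrac\lambda2\partial_t(|u|^2-1).
\]
We multiply by $\psi$ and integrate, noting that $\partial_t\psi=-4|\nabla\psi|$ and that $\psi\tilde e=0$ at $t=h$. The last term tends to zero with $h$ after an integration by parts in $t$, since $|u_h|^2\to1$ in $L^1_{loc}$ uniformly for $t\leq T'$. Gronwall's inequality now gives $\int\psi\tilde e\,dx\to0$ uniformly for $t\leq T'$. As $\psi=1$ on $B_2$, the claim follows.
\end{proof}

\end{document}
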